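\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\gw}{\omega}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
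\newcommand{\pp}{\mathfrak p}
\newcommand{\IP}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Global stability of pluriclosed and generalized K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a steady soliton for pluriclosed flow on a compact complex manifold attracts its entire Aeppli class. From any pluriclosed metric in the class, the flow converges exponentially to the soliton modulo automorphisms. No K\"ahler, curvature or symmetry hypothesis is made. For Bismut Hermitian-Einstein metrics this answers a question of Garcia-Fernandez, Jordan and Streets. We also show that generalized K\"ahler-Ricci flow converges in the generalized K\"ahler class of any compact steady soliton, and that this class is contractible. This extends the convergence theorem of Apostolov, Fu, Streets and Ustinovskiy from Calabi-Yau structures to all steady solitons, and proves their contractibility conjecture for solitons with $b_2=0$. The key point is that pluriclosed flow does not increase a natural Finsler distance on each Aeppli class.
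\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Cao \cite{Cao}, the Ricci-flat metric produced by Yau's theorem \cite{Yau} is the limit of K\"ahler-Ricci flow from every metric in its K\"ahler class. Beyond K\"ahler geometry the corresponding equation is the pluriclosed flow of Streets and Tian \cite{ST10}. It preserves generalized K\"ahler structures, and is then called generalized K\"ahler-Ricci flow (GKRF) \cite{ST12}. The canonical metrics for these flows are the steady solitons, and there are many compact non-K\"ahler examples. They include the Bismut-flat metrics on Lie groups, the solitons on Hopf surfaces \cite{S19,SU1}, which are classified in \cite{ASU,ZZ}, and the Bismut Ricci-flat threefolds of \cite{ALL}.

Apostolov, Fu, Streets and Ustinovskiy \cite{AFSU} proved that GKRF converges in the generalized K\"ahler class of a generalized Calabi-Yau geometry, and used this to study the topology of spaces of generalized K\"ahler structures. Compact generalized Calabi-Yau geometries are always K\"ahler, and in \cite[\S 1.7]{AFSU} the theory of solitons is singled out as the general problem of which theirs is a special case. In the same direction, Garcia-Fernandez, Jordan and Streets \cite[\S 1]{GJS} asked whether pluriclosed flow always converges to a Bismut Hermitian-Einstein metric when one exists.

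In this paper we prove the analogue of Cao's theorem for every compact steady soliton (Theorem \ref{t:main}), and we deduce that the generalized K\"ahler class of a soliton is contractible (Theorem \ref{t:GK}).

\subsection{Pluriclosed flow and its solitons}

Throughout, $(M^{2n},I)$ is a compact connected complex manifold. A Hermitian metric $g$, with form $\gw=g(I\cdot,\cdot)$, is \emph{pluriclosed} if $H=-d^c\gw$ is closed. Its \emph{Aeppli class} consists of the forms $\gw+(da)^{1,1}$, where $a$ is a real $1$-form. Pluriclosed flow is the equation
\begin{equation}\label{f:PCF}
\del_t\gw=-\rho^{1,1},
\end{equation}
where $\rho=\rho(g)$ is the Ricci form of the Bismut connection. A pluriclosed metric is a \emph{steady soliton} if for some function $f$
\begin{equation}\label{f:soliton}
\Rc-\tfrac14H^2+\N^2f=0,\qquad d^*H+i_{\N f}H=0.
\end{equation}
If $\theta$ is the Lee form, then the vector field $V=\frac12(\theta^\sharp-\N f)$ is real holomorphic. We write $\phi_t$ for its flow. The solution of \eqref{f:PCF} starting at a soliton $g$ is $\phi_{-t}^*g$. Pluriclosed metrics with $\rho=0$ are called \emph{Bismut Hermitian-Einstein}, and they are steady solitons \cite[Proposition 2.6]{GJS}.

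\subsection{Convergence to solitons}

Let $\Aut_0(M,I)$ be the identity component of the group of biholomorphisms. Our main result is the following.

\begin{customthm}{\ref{t:main}}
Let $g_*$ be a steady soliton on $(M,I)$, and let $g_0$ be any pluriclosed metric in its Aeppli class. The pluriclosed flow $g_t$ starting at $g_0$ exists for all time, and there is $\psi\in\Aut_0(M,I)$ preserving $V$ such that $\phi_t^*g_t\to\psi^*g_*$ exponentially in every $C^k$ norm. If $g_*$ is Bismut Hermitian-Einstein, then $g_t$ itself converges exponentially to $\psi^*g_*$.
\end{customthm}

\begin{rmk}
When a Bismut Hermitian-Einstein metric exists the flow preserves Aeppli classes, so the hypothesis on $g_0$ is necessary in the last statement. Convergence from arbitrary initial data was proved on Bismut-flat backgrounds in \cite{GJS}, and recently on K\"ahler Calabi-Yau manifolds by Streets \cite{S26}. For the solitons on Hopf surfaces it was proved for maximally symmetric generalized K\"ahler data in \cite{SU1}. The local dynamics near a general soliton were studied by Lee \cite{Lee}.
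\end{rmk}

The earlier global results rest on time-independent estimates against a special background. We compare solutions with one another instead. Give the tangent vector $(da)^{1,1}$ to an Aeppli class the length $\sup_M|a|_g$. We show that in a suitable gauge the linearization of \eqref{f:PCF} satisfies the Bochner formula
\[
\square|a|^2=-|\N^-a|^2,
\]
with no curvature term. Hence the flow does not increase the resulting distance. Although this distance is weak, we prove that a ball of definite radius about a soliton is attracted to the orbit of that soliton. The basin of attraction therefore contains a ball of fixed radius about each of its points, and so it is the whole class.

The idea of following a path of initial data comes from \cite{LWZ} and \cite[\S 7]{AFSU}. Our Bochner formula takes the place of the decay of the Ricci potential in \cite{AFSU}, which is not available for a general soliton. It resembles Streets' formula for the $(1,0)$-form potential on a K\"ahler background \cite{S16,S26}, and the resulting monotonicity is analogous to that of Calabi and Chen \cite{CC} for Calabi flow.

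The argument needs to know in advance that all solutions are immortal. This is predicted by \cite[Conjecture 5.2]{ST13}. The proof in \cite{S26} assumes that $M$ is K\"ahler, so we include a proof adapted to our setting in \S\ref{s:existence}. It is a maximum principle for the areas of holomorphic discs, in the spirit of Hamilton's isoperimetric estimate \cite{Ham}. The method of varying an extremal disc along a holomorphic frame which is unitary on the boundary, together with the K\"ahler case of the trace formula in Proposition \ref{p:frame}, is due to \cite{OAI}.

\subsection{Structure of generalized K\"ahler classes}

A generalized K\"ahler structure $m=(g,b,I,J)$ has a Poisson tensor $\sigma$. Following \cite{GS,AFSU}, let $\mathcal{GK}^{I,\sigma}(m)$ be the space of its canonical deformations, and let $[m]$ be its generalized K\"ahler class, which consists of the exact canonical deformations (see \S\ref{ss:GK}). We give both the $C^\infty$ topology. For $\sigma\neq0$ these spaces are nonlinear, and \cite[Conjecture 1.4]{AFSU} asserts that $\mathcal{GK}^{I,\sigma}(m)$ is contractible. The Calabi-Yau case is \cite[Corollary 7.7]{AFSU}; see also \cite{S26}. We call $m$ a \emph{generalized K\"ahler-Ricci soliton} if \eqref{f:soliton} holds.

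\begin{customthm}{\ref{t:GK}}
Let $m_*=(g_*,b_*,I,J_*)$ be a generalized K\"ahler-Ricci soliton on $M$.
\begin{enumerate}
\item For all initial data in $[m_*]$ the GKRF exists for all time, and $\phi_t^*(g_t,I,J_t)$ converges exponentially to $\psi^*(g_*,I,J_*)$ for some $\psi\in\Aut_0(M,I)$ preserving $\sigma$.
\item The class $[m_*]$ is contractible.
\end{enumerate}
\end{customthm}

\begin{customcor}{\ref{c:contract}}
If $m_*$ is a generalized K\"ahler-Ricci soliton and $b_2(M)=0$, then $\mathcal{GK}^{I,\sigma}(m_*)$ is contractible.
\end{customcor}

This applies to all the solitons on Hopf surfaces in \cite{SU1}, and to the standard structures on even-dimensional compact semisimple Lie groups. We also find that whether a soliton is generalized K\"ahler depends only on its Aeppli class.

\begin{customcor}{\ref{c:detect}}
A steady soliton on $(M,I)$ is part of a generalized K\"ahler structure if and only if some metric in its Aeppli class is.
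\end{customcor}

\subsection{Remarks on classes without a soliton}

We do not decide which classes contain a soliton, and we do not prove \cite[Conjecture 1.4]{AFSU} in general. The comparison between solutions does not require a soliton, however. Call an immortal solution \emph{Type III} if its Chern curvature $\Omega$ and torsion $T$ satisfy
\[
t^{1/2}|(\N^C)^k\Omega|+|(\N^C)^kT|\leq C_kt^{-(k+1)/2}\qquad(t\geq1,\ k\geq0).
\]
One such solution determines the asymptotics of all the others in its class, even if it collapses.

\begin{customthm}{\ref{t:typeIII}}
Let $\hat g_t$ be a Type III solution on $(M,I)$, and let $g_0$ be a pluriclosed metric in the Aeppli class of $\hat g_0$. Then the solution $g_t$ is immortal, and for $t\geq1$ and $k\geq0$,
\[
|\hat\N^k(g_t-\hat g_t)|_{\hat g_t}\leq C_kt^{-(k+1)/2},
\]
where $\hat\N$ is the Chern connection of $\hat g_t$.
\end{customthm}

\section{Background}

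\subsection{Pluriclosed metrics}

We identify a $2$-form $K$ with the map $Z\mapsto i_ZK$. Let $\N$ and $\N^C$ be the Levi-Civita and Chern connections, and set $\N^\pm=\N\pm\frac12g^{-1}H$. The connections $\N^\pm$ are metric, $\N^+I=0$, and
\begin{equation}\label{f:bracket}
[X,Z]=\N^\pm_XZ-\N^\mp_ZX.
\end{equation}
In holomorphic coordinates $\gw=\ii g_{j\bar k}dz^j\wedge d\bar z^k$ and $T_{jl\bar k}=\del_jg_{l\bar k}-\del_lg_{j\bar k}$. The Bismut connection $\N^+$ is given by
\begin{equation}\label{f:bismut}
\N^+_j\del_k=g^{l\bar m}\del_kg_{j\bar m}\,\del_l,\qquad \N^+_j\del_{\bar k}=g^{l\bar m}T_{jl\bar k}\,\del_{\bar m}.
\end{equation}
The form $\rho$ is $\ii$ times the trace of its curvature on $T^{1,0}M$. It represents $2\pi c_1(M)$, and by \eqref{f:bismut} we have locally
\begin{equation}\label{f:rho}
\rho=\ii\,d(\chi-\bar\chi),\qquad \chi=\left(g^{k\bar m}\del_kg_{j\bar m}-\tfrac12\del_j\log\det g\right)dz^j.
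\end{equation}
On pluriclosed metrics \eqref{f:PCF} coincides with the strictly parabolic system \cite{ST10,ST13}
\begin{equation}\label{f:SQ}
\del_tg=-S+Q,\qquad S_{j\bar l}=g^{k\bar m}\Omega_{k\bar mj\bar l},\qquad Q_{j\bar l}=g^{k\bar q}g^{p\bar m}T_{jk\bar m}\overline{T_{lq\bar p}}.
\end{equation}
We set $\square=\del_t-g^{j\bar k}\del_j\del_{\bar k}$. Our flow runs at half the speed of the flow in \cite{AFSU}.

We use the following extension criterion, which comes from the Schwarz lemma and the Calabi-type estimate for the associated generalized Hermitian metric.

\begin{prop}[{\cite{JS}, \cite[\S 5]{GJS}, \cite[\S 6]{GGS}}]\label{p:extend}
Let $g_t$ solve pluriclosed flow on $M\times[0,t_*)$, with $t_*<\infty$. If $g_t\geq cg_0$ for some $c>0$ and all $t<t_*$, then the solution extends smoothly past $t_*$.
\end{prop}

\subsection{Steady solitons}\label{ss:solitons}

The vector field $V$ of a soliton is real holomorphic by \cite[Proposition 4.1]{SU2}. The identity $\rho^{1,1}(\cdot,I\cdot)=\Rc-\frac14H^2+\frac12L_{\theta^\sharp}g$ of \cite[Proposition 8.10]{GRF} then gives
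\begin{equation}\label{f:rhoV}
\rho^{1,1}=L_V\gw.
\end{equation}
Every holomorphic Killing field $X$ commutes with $V$. Indeed, $X$ preserves $\theta$ and $H$, so $\N^2(Xf)=0$ by \eqref{f:soliton}, and $Xf$ is constant.

We will also use that a sequence $\psi_j$ of biholomorphisms is relatively compact in the complex Lie group $\Aut(M,I)$ whenever the metrics $\psi_j^*g$ are uniformly equivalent to $g$. This follows from the Arzel\`a-Ascoli theorem.

\subsection{Generalized K\"ahler structures}\label{ss:GK}

Fix a closed $3$-form $H_0$. A generalized K\"ahler structure $(g,b,I,J)$ consists of a $2$-form $b$ and a metric which is Hermitian for two complex structures, such that $-d^c_I\gw_I=H_0+db=d^c_J\gw_J$. Then $\N^-J=0$, and $\sigma=\frac12[I,J]g^{-1}$ is the real part of an $I$-holomorphic Poisson tensor \cite{Hit}. Unless we say otherwise, $\gw$, $\rho$, $V$ and types of forms refer to $I$.

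By \cite[Theorem 1.1 and \S 3]{GS}, a family of generalized K\"ahler structures is a \emph{canonical deformation} precisely when
\begin{equation}\label{f:canonical}
\del_s\gw=K^{1,1},\qquad \del_sb=-\tfrac12\big(K(I\cdot,\cdot)+K(\cdot,I\cdot)\big),\qquad \del_sI=0,\qquad \del_sJ=\sigma K
\end{equation}
for closed forms $K_s$ of type $(1,1)$ with respect to $J_s$. Such a family preserves $\sigma$. It is called \emph{exact} if the forms $K_s$ are exact. The GKRF couples \eqref{f:PCF} to $\del_tJ=\frac12L_{\theta_J^\sharp-\theta_I^\sharp}J$, and it is the canonical deformation with $K=-\rho$ \cite[Theorem 1.4]{GS}. In particular $\del_tJ=-\sigma\rho$, so GKRF exists for as long as the underlying pluriclosed flow does.

For a generalized K\"ahler-Ricci soliton, $\theta_J^\sharp-\N f$ is $J$-holomorphic by \S\ref{ss:solitons}. Hence $\frac12L_{\theta_J^\sharp-\theta_I^\sharp}J=-L_VJ$, and the GKRF is $\phi_{-t}^*(g,I,J)$. It follows that $\phi_t$ preserves $\sigma$.

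\section{Global existence}\label{s:existence}

In this section we show that if one solution on $(M,I)$ is immortal, then all of them are. The later sections use only this statement, which is Corollary \ref{c:immortal}.

\subsection{Holomorphic discs}

Fix a Hermitian metric $\hat g$, and let $\kappa\geq0$ be an upper bound for its Chern bisectional curvature. For $v\in T^{1,0}M$ write $|v|_g^2=g_{j\bar k}v^j\bar v^k$. A \emph{disc} is a holomorphic map $u$ from the open unit disc $\D$ to $M$. Set
\[
A_g(u)=\frac1{2\pi}\int_\D u^*\gw=\frac1\pi\int_\D|u'|_g^2\,dx\,dy\in[0,\infty],\qquad r(u)=|u'(0)|^2_{\hat g}.
\]
Let $\hbar(g)$ be the infimum of $\frac1{2\pi}\int v^*\gw$ over the nonconstant holomorphic maps $v:\mathbb{CP}^1\to M$, with $\hbar(g)=\infty$ if there are none.

\begin{lemma}\label{l:compact}
One has $\hbar(g)>0$. For every $\Lambda<\hbar(g)$ there is a constant $C$ such that all discs with $A_g(u)\leq\Lambda$ satisfy $(1-|z|)^2|u'(z)|_{\hat g}^2\leq CA_g(u)$.
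\end{lemma}

\begin{proof}
The function $e=|u'|^2_{\hat g}$ satisfies $\del_z\del_{\bar z}e\geq-\kappa e^2$. The mean value inequality \cite[\S 4.3]{MS} therefore gives the estimate when $A_g(u)\leq\epsilon_0$, for some $\epsilon_0>0$. Applying it to large discs in $\C$ shows that $\hbar(g)\geq\epsilon_0$.

It remains to bound $(1-|z|)|u'(z)|_{\hat g}$ when $A_g(u)\leq\Lambda$. If there were no bound, Brody's rescaling \cite{Brody} would produce a nonconstant holomorphic map $\C\to M$ of normalized area at most $\Lambda$. Its graph in $\mathbb{CP}^1\times M$ has finite area, so by Bishop's theorem \cite{Bishop} the map extends to $\mathbb{CP}^1$. This contradicts $\Lambda<\hbar(g)$.
\end{proof}

The next proposition expresses the time derivative of $A_g(u)$ along the flow as a trace of second variations. It is proved in the Appendix.

\begin{prop}\label{p:frame}
Let $g$ be pluriclosed, and let $u$ be a disc with $|u'|$ bounded. There is a holomorphic frame $E_1,\dots,E_n$ of $u^*T^{1,0}M$ which extends to a continuous frame over $\overline\D$, is $g$-unitary on $\del\D$, and has the following property. There are real numbers $q_j$ with
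\begin{equation}\label{f:trace}
\sum_{j=1}^nq_j=-\frac1{2\pi}\int_\D u^*\rho,
\end{equation}
and for each $j$ and each $k\geq0$ there is a holomorphic family of discs $u_\zeta$, with $u_0=u$ and $A_g(u_\zeta)$ smooth in $\zeta$, such that at $\zeta=0$
\[
\del_\zeta u_\zeta=z^kE_j,\qquad \del_\zeta\del_{\bar\zeta}A_g(u_\zeta)=q_j+k.
\]
If $k\geq1$, all $u_\zeta$ have the same $(k-1)$-jet at $z=0$. The property is retained under constant unitary changes of the frame.
\end{prop}

\subsection{Extremal discs}

\begin{prop}\label{p:touch}
Let $g$ be pluriclosed and let $\Theta:[0,\infty)\to\R$ be Lipschitz. Suppose that $A_g(v)\geq\Theta(r(v))$ for all discs $v$, with equality for a disc $u$ with $r=r(u)>0$. Then
\begin{equation}\label{f:touch1}
-\frac1{2\pi}\int_\D u^*\rho\geq-2n.
\end{equation}
If moreover $\Theta$ is smooth near $r$, with $\Theta'(r)>0$ and $\Theta''(r)\geq0$, then
\begin{equation}\label{f:touch2}
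-\frac1{2\pi}\int_\D u^*\rho\geq\frac{r\Theta''(r)}{\Theta'(r)}-(n-1)\kappa r.
\end{equation}
\end{prop}

\begin{proof}
We first show that $|u'|$ is bounded. Let $\delta=1-|z_0|\leq\frac14$, and let $U$ be the disc of radius $\delta/2$ about $z_0$. The Cayley transform onto the upper half-plane which sends $0$ to $\ii$ and $z_0/|z_0|$ to $0$ maps $U$ into $\{|w|<\delta\}$. The function $w+\delta^2/w$ maps $\{\operatorname{Im}w>0,\ |w|>\delta\}$ conformally onto the upper half-plane. We thus obtain an injective holomorphic map $\varphi:\D\to\D\setminus U$ with $\varphi(0)=0$ and $|\varphi'(0)|=(1-\delta^2)/(1+\delta^2)$. Then
\[
\frac1\pi\int_U|u'|_g^2\leq A_g(u)-A_g(u\circ\varphi)\leq\Theta(r)-\Theta(|\varphi'(0)|^2r)\leq C\delta^2.
\]
For small $\delta$, Lemma \ref{l:compact} applied to $u|_U$ gives $|u'(z_0)|\leq C$.

We may now use Proposition \ref{p:frame}. For each of its families, $A_g(u_\zeta)-\Theta(r(u_\zeta))$ has a minimum at $\zeta=0$. When $k=2$ the function $r(u_\zeta)$ is constant, so $q_j+2\geq0$. Summing over $j$ proves \eqref{f:touch1}.

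For \eqref{f:touch2}, set $x_j=\Theta'(r)|E_j(0)|^2_{\hat g}$ and $c_j=\IP{E_j(0),u'(0)}_{\hat g}$. After a unitary change of frame we have $c_j=0$ for $j\geq2$. When $k=1$ the center of $u_\zeta$ is fixed, so $\del_\zeta r=c_j$ and $\del_\zeta\del_{\bar\zeta}r=|E_j(0)|^2_{\hat g}$. When $k=0$, the vector $u_\zeta'(0)$ is a holomorphic section of $T^{1,0}M$ along the curve $u_\zeta(0)$, so $\del_\zeta\del_{\bar\zeta}r\geq-\kappa r|E_j(0)|^2_{\hat g}$. Hence
\begin{equation}\label{f:qj}
q_j+1\geq x_j+\Theta''(r)|c_j|^2,\qquad q_j\geq-\kappa rx_j.
\end{equation}
Using the first inequality if $x_j\geq1$ and the second if $x_j\leq1$, we get $q_j\geq-\kappa r$ for all $j$.

To improve this for $j=1$, write $u'=\sum f_jE_j$ with $f_j$ bounded and holomorphic. For $\lambda<1$, comparison with the disc $u(\lambda z)$ gives
\[
\frac1\pi\int_{\lambda<|z|<1}|u'|_g^2\leq\Theta(r)-\Theta(\lambda^2r).
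\]
Divide by $1-\lambda^2$ and let $\lambda\to1$. The frame is unitary on $\del\D$, so the mean of $\sum|f_j|^2$ over $\del\D$ is at most $r\Theta'(r)$. In particular $|f_1(0)|^2\leq r\Theta'(r)$. Since $r=f_1(0)c_1$, we find $|c_1|^2\geq r/\Theta'(r)$, and then $x_1\geq1$ by the Cauchy-Schwarz inequality. Now \eqref{f:qj} gives $q_1\geq r\Theta''(r)/\Theta'(r)$, and \eqref{f:touch2} follows from \eqref{f:trace}.
\end{proof}

\subsection{The lower bound for the metric}

\begin{prop}\label{p:lte}
Suppose $c_1(M)\cdot C\leq0$ for every rational curve $C\subset M$. Then every solution of pluriclosed flow on $(M,I)$ is immortal.
\end{prop}

\begin{proof}
Suppose that the maximal time $t_*$ is finite, and write $A_t=A_{g_t}$. The areas of rational curves do not decrease, so we may fix $\Lambda$ with $0<\Lambda<\hbar(g_0)\leq\hbar(g_t)$. Choose $t_0\in[0,t_*)$ with $(2n+1)(t_*-t_0)\leq\Lambda/2$. By Lemma \ref{l:compact} there is $C_1$ such that $r(u)\leq C_1A_{t_0}(u)$ whenever $A_{t_0}(u)\leq\Lambda$. Fix $R>C_1\Lambda$. For $\delta>0$ define
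\[
F_\delta(r)=\int_0^rx^\delta e^{(n-1)\kappa x}dx,\qquad
\Theta(r,t)=\big(\Lambda-(2n+1)(t-t_0)\big)\min\left\{\frac{F_\delta(r)}{F_\delta(R)},1\right\}.
\]
We claim that
\begin{equation}\label{f:barrier}
A_t(u)>\Theta(r(u),t)\qquad\text{whenever } r(u)>0 \text{ and } t_0\leq t<t_*.
\end{equation}
Since $F_\delta$ is convex, $\Theta\leq\Lambda\min\{r/R,1\}$. A disc violating \eqref{f:barrier} at $t_0$ would thus satisfy $r\leq C_1\Lambda r/R<r$. So \eqref{f:barrier} holds at $t_0$.

Suppose that it fails later, and let $t_1$ be the infimum of the times at which it fails. Take violating discs $u_i$ at times $\tau_i\to t_1$. Then $A_{t_1}(u_i)\leq(1+o(1))\Theta(r(u_i),\tau_i)\leq\Lambda+o(1)$. By Lemma \ref{l:compact} a subsequence converges locally uniformly to a disc $u$, and $r(u_i)\leq CF_\delta(r(u_i))$. As $F_\delta(r)=o(r)$ when $r\to0$, this forces $r=r(u)>0$. By Fatou's lemma $A_{t_1}(u)\leq\Theta(r,t_1)$, so $t_1>t_0$. Letting $t\uparrow t_1$ in \eqref{f:barrier}, we see that $g_{t_1}$, $\Theta(\cdot,t_1)$ and $u$ satisfy the hypothesis of Proposition \ref{p:touch}. Moreover, at $t=t_1$,
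\[
-\frac1{2\pi}\int_\D u^*\rho=\frac d{dt}A_t(u)\leq\del_t\Theta(r,t)=-(2n+1)\min\left\{\frac{F_\delta(r)}{F_\delta(R)},1\right\}.
\]
If $r\geq R$ this contradicts \eqref{f:touch1}. If $r<R$ it contradicts \eqref{f:touch2}, whose right side equals $\delta$. This proves \eqref{f:barrier}.

Letting $\delta\to0$ gives $A_t(u)\geq\frac\Lambda2\min\{r(u)/F_0(R),1\}$ for all discs. Apply this to $u(\lambda z)$, divide by $\lambda^2$, and let $\lambda\to0$. We obtain $g_t\geq\frac\Lambda{2F_0(R)}\hat g$ on $[t_0,t_*)$, which contradicts the maximality of $t_*$ by Proposition \ref{p:extend}.
\end{proof}

\begin{cor}\label{c:immortal}
If one solution of pluriclosed flow on $(M,I)$ is immortal, then all are. In particular this holds if $(M,I)$ admits a steady soliton.
\end{cor}

\begin{proof}
Along the immortal solution, $0<\int_C\gw_t=\int_C\gw_0-2\pi t\,c_1(M)\cdot C$ for all $t$ and all curves $C$. Thus Proposition \ref{p:lte} applies.
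\end{proof}

\section{Comparison of solutions in an Aeppli class}

\subsection{A Bochner formula for the linearized flow}

Write a real $1$-form as $a=-\ii(\gamma-\bar\gamma)$, with $\gamma=\gamma_jdz^j$, and put $\gamma_{\bar j}=\overline{\gamma_j}$. Define $\DD a=\DD_ga$ to be the real $1$-form which corresponds in this way to
\begin{equation}\label{f:D}
g^{k\bar q}\N^C_k\N^C_{\bar q}\gamma_j+g^{k\bar q}g^{p\bar m}T_{jk\bar m}\N^C_p\gamma_{\bar q}.
\end{equation}
The operator $\DD$ is real linear and elliptic, with scalar principal symbol.

\begin{lemma}\label{l:bochner}
Let $g$ be pluriclosed.
\begin{enumerate}
\item The variation of $\rho$ in the direction $\delta\gw=(da)^{1,1}$ is $\delta\rho=-d\DD a$.
\item If $g_t$ solves pluriclosed flow and $\del_ta=\DD a$, then $\square|a|^2=-|\N^-a|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variation of the metric is $h_{j\bar k}=\del_{\bar k}\gamma_j+\del_j\gamma_{\bar k}$. Its trace is $\nu+\bar\nu$, where $\nu=g^{p\bar q}\del_p\gamma_{\bar q}$. From \eqref{f:rho},
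\begin{align*}
\delta\chi_j-\tfrac12\del_j(\nu-\bar\nu)
&=g^{k\bar m}\del_kh_{j\bar m}-g^{k\bar q}g^{p\bar m}h_{p\bar q}\del_kg_{j\bar m}-\del_j\nu\\
&=g^{k\bar q}\left(\del_k\del_{\bar q}\gamma_j-g^{p\bar m}\del_kg_{j\bar m}\del_{\bar q}\gamma_p\right)
+g^{k\bar q}g^{p\bar m}\left(\del_jg_{k\bar m}-\del_kg_{j\bar m}\right)\del_p\gamma_{\bar q}.
\end{align*}
This is \eqref{f:D}. Since $\nu-\bar\nu$ is imaginary, the correction on the left changes $\delta\chi-\overline{\delta\chi}$ by an exact form. This proves (1).

For (2) we compute in a unitary frame at a point. By \eqref{f:SQ},
\[
\del_t|\gamma|^2=(S-Q)_{j\bar l}\gamma_{\bar j}\gamma_l+2\operatorname{Re}\big(\gamma_{\bar j}\del_t\gamma_j\big).
\]
The commutation rule
\begin{equation}\label{f:commute}
\N^C_{\bar k}\N^C_k\gamma_j=\N^C_k\N^C_{\bar k}\gamma_j+S_{j\bar l}\gamma_l
\end{equation}
gives
\[
\del_k\del_{\bar k}|\gamma|^2=S_{j\bar l}\gamma_{\bar j}\gamma_l+2\operatorname{Re}\big(\gamma_{\bar j}\N^C_k\N^C_{\bar k}\gamma_j\big)+|\N^C_k\gamma_j|^2+|\N^C_{\bar p}\gamma_k|^2.
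\]
Put $W_{k\bar p}=T_{jk\bar p}\gamma_{\bar j}$, so that $Q_{j\bar l}\gamma_{\bar j}\gamma_l=|W|^2$. Subtracting, we obtain
\begin{align*}
\square|\gamma|^2&=-|\N^C_k\gamma_j|^2-|\N^C_{\bar p}\gamma_k|^2-|W|^2+2\operatorname{Re}\big(W_{k\bar p}\overline{\N^C_{\bar p}\gamma_k}\big)\\
&=-|\N^C_k\gamma_j|^2-|\N^C_{\bar p}\gamma_k-W_{k\bar p}|^2.
\end{align*}
On the other hand, \eqref{f:bracket} and \eqref{f:bismut} give
\begin{equation}\label{f:nablaminus}
\N^-_ka_j=-\ii\,\N^C_k\gamma_j,\qquad \N^-_{\bar p}a_k=-\ii\big(\N^C_{\bar p}\gamma_k-W_{k\bar p}\big).
\end{equation}
The remaining components of $\N^-a$ are the conjugates of these, and $|a|^2=2|\gamma|^2$. This proves (2).
\end{proof}

\begin{defn}
A \emph{path of speed at most $\ell$} is a continuous, piecewise smooth family $g^s$, $s\in[0,1]$, of pluriclosed metrics, together with a piecewise smooth family of $1$-forms $a^s$, such that $\del_s\gw^s=(da^s)^{1,1}$ and $|a^s|_{g^s}\leq\ell$.
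\end{defn}

\begin{prop}\label{p:nonexp}
Let $(g^s,a^s)$ be a path of speed at most $\ell$. Suppose the solutions $g^s_t$ starting at $g^s$ exist on a common time interval, and let $a_t^s$ solve $\del_ta=\DD_{g_t^s}a$ with $a_0^s=a^s$. Then for each $t$, $(g_t^s,a_t^s)$ is a path of speed at most $\ell$, and $\del_tda_t^s=-\del_s\rho(g_t^s)$.
\end{prop}

\begin{proof}
By Lemma \ref{l:bochner}(1), $(da_t^s)^{1,1}$ solves the linearization of \eqref{f:PCF}, as does $\del_s\gw_t^s$. Both forms are pluriclosed, so both solve the linearization of the strictly parabolic system \eqref{f:SQ}. They agree at $t=0$, hence for all $t$. The last identity now follows from Lemma \ref{l:bochner}(1). The bound on the speed follows from Lemma \ref{l:bochner}(2) and the maximum principle.
\end{proof}

\subsection{Parallel forms}

The forms on which the Bochner formula gives no decay generate automorphisms. Let $\pp(g)$ be the finite-dimensional space of $1$-forms $p$ with $\N^-p=0$. For $p\in\pp(g)$ set $Y_p=-\frac12Ip^\sharp$, and let $\psi_p$ be the time one flow of $Y_p$.

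\begin{lemma}\label{l:parallel}
Let $g$ be pluriclosed and $p\in\pp(g)$.
\begin{enumerate}
\item The field $p^\sharp$ is holomorphic and Killing, and $L_{Y_p}\gw=(dp)^{1,1}$.
\item One has $\DD p=(-S+Q)(p^\sharp,\cdot)$.
\item Suppose $(g,b,I,J)$ is generalized K\"ahler. Then $L_{p^\sharp}J=0$ if and only if $dp$ has type $(1,1)$ with respect to $J$. In that case $L_{Y_p}J=\sigma\,dp$ and $L_{Y_p}\sigma=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{f:bracket} we have $L_XI=-[\N^-X,I]$ for every vector field $X$. So $p^\sharp$ is holomorphic, and hence so is $Y_p$. It is Killing because the torsion of $\N^-$ is totally skew. Again by \eqref{f:bracket}, $dp(Z,W)=(\N^+_Zp)(W)-(\N^-_Wp)(Z)$. Thus $\N^+p^\sharp=g^{-1}dp$ and $\N^+Y_p=-\frac12Ig^{-1}dp$. It follows that
\[
(L_{Y_p}g)(Z,W)=\tfrac12\big(dp(Z,IW)+dp(W,IZ)\big)=(dp)^{1,1}(Z,IW),
\]
which proves (1). For (2), note that by \eqref{f:nablaminus} and \eqref{f:commute} the two terms of \eqref{f:D} are $-S_{j\bar l}\gamma_l$ and $Q_{j\bar l}\gamma_l$.

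For (3), we have $L_XJ=-[\N^+X,J]$. Hence $L_{p^\sharp}J=0$ exactly when $g^{-1}dp$ commutes with $J$, and then $L_{Y_p}J=\frac12[I,J]g^{-1}dp$. In this case $p^\sharp$ preserves $g$, $I$, $J$, and therefore $\sigma$. Since $\sigma$ is the real part of an $I$-holomorphic tensor, $Ip^\sharp$ preserves it too.
\end{proof}

\subsection{Smoothing of short paths}

A bound on the speed does not control $\del_sg$, which involves a derivative of $a$. We show that it does so after the flow has run for a unit of time. In this subsection $\hat g_t$, $t\in[0,1]$, is a fixed solution, with Chern connection $\hat\N$, and norms are taken with respect to $\hat g_t$. Constants depend only on $n$ and on bounds for the curvature and torsion of $\hat g_t$ and their covariant derivatives. We begin with a Bernstein estimate of the kind used by Simon \cite{Simon}.

\begin{lemma}\label{l:interior}
There are $\epsilon,C_k>0$ with the following property. Let $g_t$ be a solution with $|g_t-\hat g_t|\leq\epsilon$ on $[t_1-\tau,t_1]\subset[0,1]$. If $\del_ta=\DD_{g_t}a$ and $|a|_{g_t}\leq\ell$ on this interval, then $|\hat\N^ka|\leq C_k\ell\tau^{-k/2}$ at time $t_1$.
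\end{lemma}

\begin{proof}
Let $h=g-\hat g$. By \eqref{f:SQ}, $\del_th-g^{j\bar k}\hat\N_j\hat\N_{\bar k}h$ is a polynomial of degree two in $\hat\N h$, whose coefficients are smooth functions of $h$ and of the curvature and torsion of $\hat g$. Hence for $\epsilon\leq\frac12$,
\[
\square|h|^2\leq-c|\hat\N h|^2+C\epsilon(1+|\hat\N h|^2),\qquad
\square|\hat\N h|^2\leq-c|\hat\N^2h|^2+C(1+|\hat\N h|^4).
\]
The function $G=(\epsilon+|h|^2)|\hat\N h|^2$ therefore satisfies
\[
\square G\leq-c\epsilon|\hat\N^2h|^2-c|\hat\N h|^4+C\epsilon\big(1+|\hat\N h|^4+|\hat\N h|^2|\hat\N^2h|\big).
\]
Fix $\epsilon$ so small that the right side is at most $C-G^2$. The maximum principle then gives $|\hat\N h|^2\leq C/\tau$ on $[t_1-\tau/2,t_1]$.

Now rescale parabolically so that $\tau=1$, and pull back by the exponential maps of $\hat g_{t_1}$ to balls of a fixed size. Each component of $h$ solves a uniformly parabolic equation with bounded right side and spatially Lipschitz coefficients. Interior H\"older, $L^p$ and Schauder estimates bound all derivatives of $h$ on smaller cylinders. Interior estimates for the linear system $\del_ta=\DD a$ then give the result.
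\end{proof}

\begin{prop}\label{p:smoothing}
There are $\ell_0,C_k>0$ with the following property. In the setting of Proposition \ref{p:nonexp}, suppose that the solutions exist on $[0,1]$, that $g^0_t=\hat g_t$, and that $\ell\leq\ell_0$. Then for all $s$ and $k$,
\[
\|a_1^s\|_{C^k}+\|g_1^s-\hat g_1\|_{C^k}\leq C_k\ell.
\]
\end{prop}

\begin{proof}
Let $s_1\in[0,1]$ be maximal such that $|g_t^s-\hat g_t|\leq\epsilon$ whenever $s\leq s_1$ and $s/2\leq t\leq1$. For $s<s_1$ and $t\in[s_1/2,1]$ we may apply Lemma \ref{l:interior} to $g^s$ with $t_1=t$ and $\tau=(s_1-s)/2$. This gives $|\del_sg_t^s|\leq C\ell(s_1-s)^{-1/2}$. Integrating in $s$,
\[
|g_t^{s_1}-\hat g_t|\leq2C\ell\qquad\text{for } s_1/2\leq t\leq1.
\]
If $2C\ell_0<\epsilon$, continuity forces $s_1=1$. Lemma \ref{l:interior}, with $t_1=1$ and $\tau=\frac12$, now bounds $a_1^s$. Integrating in $s$ bounds $g_1^s-\hat g_1$.
\end{proof}

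\begin{thm}\label{t:typeIII}
Let $\hat g_t$ be a Type III solution on $(M,I)$, and let $g_0$ be a pluriclosed metric in the Aeppli class of $\hat g_0$. Then the solution $g_t$ is immortal, and for $t\geq1$ and $k\geq0$,
\[
|\hat\N^k(g_t-\hat g_t)|_{\hat g_t}\leq C_kt^{-(k+1)/2}.
\]
\end{thm}

\begin{proof}
The segment from $\hat g_0$ to $g_0$ is a path of some finite speed $\ell$. By Corollary \ref{c:immortal} and Proposition \ref{p:nonexp} it evolves for all time through paths of speed at most $\ell$. Restrict to $[t_0,2t_0]$, and divide the metrics, the forms $a$ and time by $t_0$. The speed becomes at most $\ell t_0^{-1/2}$, while the rescaled $\hat g$ satisfies bounds independent of $t_0\geq1$. For large $t_0$, Proposition \ref{p:smoothing} gives the estimate at time $2t_0$. On bounded time intervals the estimate is trivial.
\end{proof}

\section{Convergence in Aeppli class}\label{s:conv}

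Fix a steady soliton $g_*$ with vector field $V$. By Corollary \ref{c:immortal}, all solutions on $(M,I)$ are immortal.

\subsection{The modified flow}

With a view to \S\ref{s:GK}, we keep track of whole $2$-forms and not only of their $(1,1)$ parts. Consider the convex set
\[
\PP=\{B \text{ an exact real $2$-form}\ |\ \gw_B:=\gw_*+B^{1,1}>0\}.
\]
The metrics $g_B$ are exactly the pluriclosed metrics in the Aeppli class of $g_*$. The \emph{modified flow} on $\PP$ is
\begin{equation}\label{f:modified}
\del_tB=\rho(g_*)-\rho(g_B)+L_VB.
\end{equation}
If $g_t$ is the pluriclosed flow starting at $g_B$, then the solution starting at $B$ is
\begin{equation}\label{f:Bt}
B_t=\phi_t^*\left(B+\int_0^t\big(\rho(\phi_{-\tau}^*g_*)-\rho(g_\tau)\big)\,d\tau\right),\qquad g_{B_t}=\phi_t^*g_t.
\end{equation}

Let $\dist(B,B')$ be the infimum of the numbers $\ell$ for which $B$ and $B'$ are joined by a piecewise smooth path $B^s\in\PP$, $s\in[0,1]$, with $\del_sB^s=da^s$ and $|a^s|_{g_{B^s}}\leq\ell$. This satisfies the triangle inequality. Using segments, and primitives given by Hodge theory, we see that it is finite and continuous in the $C^\infty$ topology.

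If such a path is moved by the modified flow, then by Proposition \ref{p:nonexp} and \eqref{f:Bt} we have $\del_sB_t^s=da_t^s$ and $|a_t^s|_{g_{B^s_t}}\leq\ell$, where now
\[
\del_ta=\DD^Va,\qquad \DD^V:=\DD+L_V.
\]
In particular,
\begin{equation}\label{f:nonexp}
\dist(B_t,B'_t)\leq\dist(B,B').
\end{equation}

Let $\FF$ be the set of stationary points $B$ of \eqref{f:modified} such that $g_B=\psi^*g_*$ for some $\psi\in\Aut_0(M,I)$ preserving $V$. It contains $0$, and it is closed in $\PP$ by \S\ref{ss:solitons}. For $B\in\FF$ the metric $g_B$ is a soliton with vector field $V$. The triples $(g_B,I,V)$ are all isomorphic, so the constants below are uniform over $\FF$.

\begin{lemma}\label{l:move}
Let $B'\in\FF$, $g'=g_{B'}$ and $p\in\pp(g')$. Then $\DD^V_{g'}p=0$, and
\[
B'+d\int_0^1\psi_{sp}^*p\,ds\in\FF.
\]
\end{lemma}

\begin{proof}
The holomorphic Killing field $p^\sharp$ commutes with $V$, and hence so does $Y_p$. By Lemma \ref{l:parallel}(2) and \eqref{f:rhoV}, $\DD p=-(L_Vg')(p^\sharp,\cdot)=-L_Vp$.

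Let $B^s$ solve $\del_sB^s=d\psi_{sp}^*p$ with $B^0=B'$. By Lemma \ref{l:parallel}(1) its metric is $\psi_{sp}^*g'$. This is a soliton with vector field $V$, for which $\psi_{sp}^*p$ is parallel. By Lemma \ref{l:bochner}(1) and the computation just made, the $s$-derivative of the right side of \eqref{f:modified} is $d\DD^V(\psi_{sp}^*p)=0$. So every $B^s$ is stationary.
\end{proof}

\begin{lemma}\label{l:linear}
Let $B'\in\FF$, and let $P_t$ be the semigroup generated by $\DD^V_{g'}$ on continuous $1$-forms, with the supremum norm of $g'=g_{B'}$. Then $\|P_t\|\leq1$, and as $t\to\infty$ the operators $P_t$ converge in norm to a projection $\Pi$ onto $\pp(g')$.
\end{lemma}

\begin{proof}
For $a_t=P_ta$, Lemma \ref{l:bochner}(2) pulled back by $\phi_t$ reads $(\square-V)|a_t|^2=-|\N^-a_t|^2$. So $\max|a_t|$ is nonincreasing. By interior estimates, there are $t_i\to\infty$ such that $a_{t_i+t}$ converges smoothly to a solution on $M\times\R$ whose maximal norm is constant in time. By the strong maximum principle this solution has constant norm, and so it is $\N^-$-parallel. Thus $a_{t_i}\to p\in\pp(g')$. Since $P_tp=p$ by Lemma \ref{l:move}, $\max|a_t-p|$ is nonincreasing, and $a_t\to p=:\Pi a$. Finally, $P_{t+1}-\Pi=(P_t-\Pi)P_1$ and $P_1$ is compact, so the convergence holds in norm.
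\end{proof}

\subsection{A uniform basin of attraction}

\begin{prop}\label{p:basin}
There are $\eta,c,C_k>0$ with the following property. If $B'\in\FF$, $B\in\PP$ and $\dist(B,B')<\ell\leq\eta$, then $B_t$ converges to some $B_\infty\in\FF$. In the norms of $g'=g_{B'}$,
\[
\|B_\infty-B'\|_{C^k}\leq C_k\ell,\qquad \|B_t-B_\infty\|_{C^k}\leq C_k\ell e^{-ct}\quad(t\geq1).
\]
\end{prop}

\begin{proof}
Join $B'$ to $B$ by a path of speed at most $\ell$, move it by the modified flow, and set $\alpha_t=\int_0^1a_t^s\,ds$. Then $B_t=B'+d\alpha_t$. Assume $\eta\leq\ell_0$. Proposition \ref{p:smoothing}, applied on $[t-1,t]$ to the corresponding solutions of \eqref{f:PCF}, gives
\begin{equation}\label{f:small}
\|a_t^s\|_{C^k}+\|B_t^s-B'\|_{C^k}\leq C_k\ell\qquad(t\geq1).
\end{equation}
Consequently $|\del_t\alpha-\DD^V_{g'}\alpha|\leq C\ell^2$ for $t\geq1$. Let $p=\Pi\alpha_1$. For $\tau>1$, Duhamel's formula and Lemma \ref{l:linear} give
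\begin{equation}\label{f:duhamel}
|p|\leq C\ell,\qquad |\alpha_\tau-p|\leq C\ell\,\|P_{\tau-1}-\Pi\|+C\tau\ell^2.
\end{equation}
Put $\beta=\int_0^1\psi_{sp}^*p\,ds$ and $B''=B'+d\beta$, which lies in $\FF$ by Lemma \ref{l:move}. Since $\pp(g')$ has finite dimension, $|\beta-p|\leq C\ell^2$ and $\|B''-B'\|_{C^k}\leq C_k\ell$. The segment from $B''$ to $B_\tau$ has velocity $d(\alpha_\tau-\beta)$, and its metrics are within $C\ell$ of $g'$. Hence
\[
\dist(B_\tau,B'')\leq C\ell\,\|P_{\tau-1}-\Pi\|+C\tau\ell^2<\ell/2,
\]
provided that we fix first $\tau$ large and then $\eta$ small.

Iterating, we obtain $B^{(j)}\in\FF$ with $B^{(0)}=B'$ and $\dist(B_{j\tau},B^{(j)})<2^{-j}\ell$. In the norms of $g_{B^{(j)}}$ we have, using \eqref{f:small},
\[
\|B^{(j+1)}-B^{(j)}\|_{C^k}\leq C_k2^{-j}\ell,\qquad \|B_t-B^{(j)}\|_{C^k}\leq C_k2^{-j}\ell\quad(t\geq j\tau+1).
\]
The $C^k$ norms of consecutive metrics differ by factors of at most $1+C_k2^{-j}\ell$, so they are all uniformly equivalent to those of $g'$. Thus $B^{(j)}$ converges to some $B_\infty\in\FF$, and the estimates follow by summing.
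\end{proof}

\subsection{Main result}

\begin{prop}\label{p:retract}
For every $B\in\PP$, the modified flow converges exponentially to some $B_\infty\in\FF$. The map $(B,t)\mapsto B_t$ is continuous on $\PP\times[0,\infty]$.
\end{prop}

\begin{proof}
The first claim holds for $B=0$. Suppose that it holds for $B$, and that $\dist(\tilde B,B)<\eta/2$. By \eqref{f:nonexp},
\[
\dist(\tilde B_t,B_\infty)\leq\dist(\tilde B,B)+\dist(B_t,B_\infty)<\eta
\]
for large $t$. By Proposition \ref{p:basin} the claim holds for $\tilde B$. Every point of $\PP$ is reached from $0$ in finitely many such steps along a segment.

Continuity at finite times is the continuous dependence of solutions on their initial data. For continuity at $(B,\infty)$, fix $\ell\leq\eta$ and choose $t_0$ with $\dist(B_{t_0},B_\infty)<\ell/2$. For $\tilde B$ near $B$ we have $\dist(\tilde B_{t_0},B_\infty)<\ell$. Proposition \ref{p:basin} then gives $\|\tilde B_t-B_\infty\|_{C^k}\leq2C_k\ell$ for all $t\in[t_0+1,\infty]$.
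\end{proof}

\begin{thm}\label{t:main}
Let $g_*$ be a steady soliton on $(M,I)$, and let $g_0$ be any pluriclosed metric in its Aeppli class. The pluriclosed flow $g_t$ starting at $g_0$ exists for all time, and there is $\psi\in\Aut_0(M,I)$ preserving $V$ such that $\phi_t^*g_t\to\psi^*g_*$ exponentially in every $C^k$ norm. If $g_*$ is Bismut Hermitian-Einstein, then $g_t$ itself converges exponentially to $\psi^*g_*$.
\end{thm}

\begin{proof}
Write $g_0=g_B$ and apply Corollary \ref{c:immortal}, Proposition \ref{p:retract} and \eqref{f:Bt}. If $\rho(g_*)=0$, then $V$ is Killing for $g_*$ by \eqref{f:rhoV}. The maps $\phi_t$ are then isometries of $\psi^*g_*$, and can be removed.
\end{proof}

\section{Convergence in generalized K\"ahler class}\label{s:GK}

Let $m_*=(g_*,b_*,I,J_*)$ be a generalized K\"ahler-Ricci soliton. We first realize $[m_*]$ as an invariant subset of $\PP$, and then identify the set onto which it retracts.

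\subsection{The class as an invariant set}

For $B\in\PP$ define
\[
m_B=(g_B,b_B,I,J_B),\qquad b_B=b_*-\tfrac12\big(B(I\cdot,\cdot)+B(\cdot,I\cdot)\big),\qquad J_B=J_*+\sigma B.
\]
Decomposing $dB=0$ into types shows that $-d^c\gw_B=H_0+db_B$. The pair $(g_B,b_B)$ determines $B$ algebraically. By \eqref{f:canonical}, an exact canonical deformation of $m_*$ ends at $m_B$, where $B=\int K_s\,ds$. We therefore regard $[m_*]$ as a topological subspace of $\PP$.

For an endomorphism $J$ and a $2$-form $B$, set
\[
N_J(B)=B(J\cdot,\cdot)+B(\cdot,J\cdot)+B(\sigma B\cdot,\cdot).
\]
Since $\sigma$ is skew,
\begin{equation}\label{f:N}
N_J(B+\tilde B)=N_J(B)+N_{J+\sigma B}(\tilde B).
\end{equation}
Thus the derivative of $N_J$ at $B$ sends $K$ to $K(J'\cdot,\cdot)+K(\cdot,J'\cdot)$, where $J'=J+\sigma B$. It follows that $N_{J_*}(\int K_s\,ds)=0$ along every canonical deformation of $m_*$, exact or not. In particular,
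\begin{equation}\label{f:quadric}
N_{J_{B'}}(B-B')=0\qquad\text{for all } B,B'\in[m_*].
\end{equation}

\begin{lemma}\label{l:invariant}
If $B\in[m_*]$, then $B_t\in[m_*]$ for all finite $t$. Moreover $(g_{B_t},I,J_{B_t})=\phi_t^*(g_t,I,J_t)$, where $(g_t,b_t,I,J_t)$ is the GKRF starting at $m_B$.
\end{lemma}

\begin{proof}
Put $R_t=B-\int_0^t\rho(g_\tau)\,d\tau$, and let $R_t^*$ be the same form for the solution starting at $m_*$. Then $B_t=\phi_t^*(R_t-R_t^*)$. Since GKRF is a canonical deformation,
\[
J_t=J_*+\sigma R_t,\qquad \phi_{-t}^*J_*=J_*+\sigma R_t^*,\qquad N_{J_*}(R_t)=N_{J_*}(R_t^*)=0.
\]
Subtract, use \eqref{f:N}, and pull back by $\phi_t$, which preserves $\sigma$. We get $\phi_t^*J_t=J_{B_t}$ and $N_{J_*}(B_t)=0$. In particular $m_{B_t}$ is generalized K\"ahler.

Apply this to each member of an exact canonical deformation $B^s$ from $0$ to $B$. The structures $m_{B_t^s}$ start at $m_*$ and satisfy \eqref{f:canonical} with the exact form $K=\del_sB_t^s$. Differentiating $N_{J_*}(B_t^s)=0$ in $s$ shows that $K$ has type $(1,1)$ with respect to $J_{B_t^s}$. So this family is an exact canonical deformation.
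\end{proof}

\subsection{The orbit of the soliton}

Let $\pp_J=\{p\in\pp(g_*)\ |\ L_{p^\sharp}J_*=0\}$, and set
\[
B(p)=d\int_0^1\psi_{sp}^*p\,ds,\qquad \OO=\{B(p)\ |\ p\in\pp_J\}.
\]
By Lemma \ref{l:parallel}, $\psi_p$ preserves $\sigma$, the triple underlying $m_{B(p)}$ is $\psi_p^*(g_*,I,J_*)$, and $s\mapsto B(sp)$ is an exact canonical deformation. With Lemma \ref{l:move} this shows that $\OO\subset[m_*]\cap\FF$.

\begin{lemma}\label{l:orbit}
For $p,q\in\pp_J$ the fields $Y_p$ and $Y_q$ commute, and
\begin{equation}\label{f:cocycle}
B(p+q)=B(p)+\psi_p^*B(q).
\end{equation}
The set $\OO$ is homeomorphic to a Euclidean space.
\end{lemma}

\begin{proof}
The fields $p^\sharp$, $p\in\pp_J$, are the $J_*$-holomorphic $\N^-$-parallel vector fields. They preserve $g_*$ and $H$, and $\N^-J_*=0$, so they form a Lie algebra which is complex under $J_*$. For $X$ in this algebra, $X$ and $J_*X$ are Killing. Hence $\ad_X$ and $J_*\ad_X$ are both skew for the $L^2$ product. But $J_*\ad_X$ is also symmetric, being a product of commuting skew operators. So the algebra is abelian. As its elements are $I$-holomorphic, the fields $p^\sharp,q^\sharp,Y_p,Y_q$ all commute.

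Since $\IP{p,q}$ is constant, $i_{q^\sharp}dp=L_{q^\sharp}p=0$. Using $q=2i_{Y_q}\gw_*$ and $2IY_q=q^\sharp$, we obtain
\[
L_{Y_p}q=2i_{Y_q}(dp)^{1,1}=i_{Y_q}dp,\qquad\text{and so}\qquad L_{Y_p}dq=L_{Y_q}dp.
\]
Consider the $1$-form on the vector space $\pp_J$, with values in $2$-forms, whose value at $p$ on the vector $q$ is $\psi_p^*dq$. The last identity says that it is closed. The map $B(\cdot)$ is its primitive, and integration from $p$ to $p+q$ gives \eqref{f:cocycle}.

The closure $\mathsf A$ of $\{\psi_p\ |\ p\in\pp_J\}$ in $\Aut(M,I)$ is a connected abelian Lie group. Let $\mathsf T$ be its maximal compact subgroup, so that $\mathsf A/\mathsf T$ is a vector group. Let $\mathfrak c$ be the kernel of the linear map $\pp_J\to\mathsf A/\mathsf T$, and choose a complement $\mathfrak b$.

We claim that $Y_q$ is Killing for $q\in\mathfrak c$. The commuting fields $Y_q$ and $IY_q$ generate relatively compact groups. Hence the entire function $\zeta\mapsto\operatorname{Ad}(\exp\zeta Y_q)$ is bounded, and by Liouville's theorem $Y_q$ is invariant under $\Aut_0(M,I)$. Next, $\mathsf A$ preserves $V$. It also preserves the Aeppli class of $\gw_*$, which is a closed affine subspace because Aeppli cohomology has finite dimension. Average $g_*$ over $\mathsf T$ and apply Theorem \ref{t:main} to the resulting metric. The limit $\psi^*g_*$ is $\mathsf T$-invariant. So $\psi_*Y_q=Y_q$ is Killing for $g_*$, as claimed.

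It follows that $\psi_{sq}^*q=q$ and $B(q)=dq$ for $q\in\mathfrak c$. By \eqref{f:cocycle}, the map
\[
\mathfrak b\times d\mathfrak c\to\OO,\qquad (p,dq)\mapsto B(p)+\psi_p^*dq,
\]
is a continuous surjection, and the metric of the image is $\psi_p^*g_*$. If $\psi_p^*g_*=\psi_{p'}^*g_*$ with $p,p'\in\mathfrak b$, then $\psi_{p-p'}$ is an isometry, so it lies in $\mathsf T$, and $p=p'$. Thus the map is injective. If the images of $(p_j,dq_j)$ converge in $\OO$, then the $\psi_{p_j}$ are relatively compact in $\mathsf A$ by \S\ref{ss:solitons}. So the $p_j$ are bounded, and then so are the $dq_j$. The map is therefore proper, and hence a homeomorphism.
\end{proof}

\subsection{Convergence and contractibility}

\begin{thm}\label{t:GK}
Let $m_*=(g_*,b_*,I,J_*)$ be a generalized K\"ahler-Ricci soliton on $M$.
\begin{enumerate}
\item For all initial data in $[m_*]$ the GKRF exists for all time, and $\phi_t^*(g_t,I,J_t)$ converges exponentially to $\psi^*(g_*,I,J_*)$ for some $\psi\in\Aut_0(M,I)$ preserving $\sigma$.
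\item The class $[m_*]$ is contractible.
\end{enumerate}
\end{thm}

\begin{proof}
We claim that, after decreasing $\eta$, the limit in Proposition \ref{p:basin} lies in $\OO$ whenever $B\in[m_*]$ and $B'=B(q')\in\OO$. We use the notation of that proof, and write $J'=J_{B'}$. Consider the linear map
\[
\lambda(a)=da(J'\cdot,\cdot)+da(\cdot,J'\cdot).
\]
By Lemma \ref{l:invariant}, \eqref{f:quadric} and \eqref{f:small}, we have $|\lambda(\alpha_\tau)|\leq C\ell^2$. Measure $\lambda(a)$ in the norm dual to $C^1$, in which $\|\lambda(a)\|\leq C\sup|a|$. Then
\[
\|\lambda(p)\|\leq C\sup|\alpha_\tau-p|+C\ell^2.
\]
By Lemma \ref{l:parallel}(3), the kernel of $\lambda$ on the finite-dimensional space $\pp(g')$ is $\psi_{q'}^*\pp_J$. We may therefore replace $p$ by its orthogonal projection $\psi_{q'}^*q$ onto this kernel, changing only the constants in \eqref{f:duhamel}. These constants do not depend on $q'$, since $\psi_{q'}$ identifies all the data at $B'$ with those at $0$. With this choice, \eqref{f:cocycle} gives $B''=B(q'+q)$, where $|q|\leq C\ell$. The iteration now produces $q_j\in\pp_J$ with $|q_j|\leq C2^{-j}\ell$, and $B_\infty=B(q'+\sum q_j)$. This proves the claim.

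Given any $B\in[m_*]$, cut an exact canonical deformation from $0$ to $B$ into steps of distance less than $\eta/2$. The induction in Proposition \ref{p:retract}, with the claim and Lemma \ref{l:invariant}, shows that $B_\infty\in\OO$. Together with Lemma \ref{l:invariant} this proves (1). By Proposition \ref{p:retract}, the map $(B,t)\mapsto B_t$, $t\in[0,\infty]$, is then a strong deformation retraction of $[m_*]$ onto $\OO$. So (2) follows from Lemma \ref{l:orbit}.
\end{proof}

\begin{cor}\label{c:contract}
If $m_*$ is a generalized K\"ahler-Ricci soliton and $b_2(M)=0$, then $\mathcal{GK}^{I,\sigma}(m_*)$ is contractible.
\end{cor}

\begin{proof}
Every canonical deformation is exact, so $\mathcal{GK}^{I,\sigma}(m_*)=[m_*]$.
\end{proof}

\begin{cor}\label{c:detect}
A steady soliton on $(M,I)$ is part of a generalized K\"ahler structure if and only if some metric in its Aeppli class is.
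\end{cor}

\begin{proof}
Let $g_*$ be the soliton, and run GKRF from a generalized K\"ahler structure whose metric lies in its Aeppli class. By Theorem \ref{t:main}, $\phi_t^*g_t\to\psi^*g_*$. The tensors $\phi_t^*J_t$ are orthogonal and $\N^-$-parallel for these metrics, so they are bounded in every $C^k$. A subsequence converges to a complex structure $J_\infty$, and $(g_*,I,\psi_*J_\infty)$ satisfies the generalized K\"ahler equations. The converse is trivial.
\end{proof}

\section{Appendix: variations of Lipschitz discs}

We prove Proposition \ref{p:frame}. The construction follows that of \cite{OAI} for K\"ahler metrics. Here we check that for pluriclosed metrics the second variation of area is still a boundary integral, now governed by the Bismut connection. We write $z=e^{\ii\vartheta}$ on $\del\D$, and $\oint$ for the mean value over $\del\D$.

\subsection{Coordinates and frames}

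The map $u$ is Lipschitz on $\overline\D$. By Forstneri\v c \cite[Theorem 1.2]{For}, the graph of a continuous map $\overline\D\to M$ which is holomorphic on $\D$ has a neighborhood in $\C\times M$ that is biholomorphic, preserving fibers, to an open set in a holomorphic vector bundle over a neighborhood of $\overline\D$. This bundle is trivial over a slightly larger disc. We thus have a holomorphic map $\Psi$ from an open subset of $\C\times\C^n$ to $M$, with $\Psi_w$ invertible, such that $u(z)=\Psi(z,w(z))$ for a Lipschitz holomorphic function $w$.

Let $\mathcal W$ be the algebra of holomorphic functions on $\D$ whose derivative lies in the Hardy space $H^2$. It embeds in $C^0(\overline\D)$, $W^{1,2}(\D)$ and $W^{1,2}(\del\D)$, and the dilates of any element converge to it in $\mathcal W$. The components of $w$ lie in $\mathcal W$.

Let $h$ be the matrix of $g$ in the frame $\Psi_w$ along $\del\D$. It is Lipschitz and positive definite. The Fej\'er means $h_i$ of $h^{-1}$ are uniformly Lipschitz, uniformly positive trigonometric polynomials which converge uniformly to $h^{-1}$. By the matrix Fej\'er-Riesz theorem \cite{RR}, $h_i=e_ie_i^*$ on $\del\D$ for polynomial matrices $e_i$ which are invertible on $\overline\D$. By the maximum principle, $e_i$ and $e_i^{-1}$ are uniformly bounded on $\overline\D$.

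The matrix $X_i=e_i^{-1}\del_\vartheta e_i$ has only positive Fourier modes, and $X_i+X_i^*=e_i^{-1}(\del_\vartheta h_i)(e_i^*)^{-1}$ is uniformly bounded. Hence $X_i$ is bounded in $L^2$, and $e_i$ is bounded in $\mathcal W$. A subsequence converges uniformly to a matrix $e$ with entries in $\mathcal W$, invertible on $\overline\D$, such that $e^*he=1$ on $\del\D$. Let $E_1,\dots,E_n$ be the columns of $\Psi_we$.

\subsection{The second variation}

For $v\in\mathcal W^n$, set $u_\zeta(z)=\Psi(z,w(z)+\zeta v(z))$ and $W=\Psi_wv$. Then $A_g(u_\zeta)$ is smooth for small $\zeta$. We claim that
\begin{equation}\label{f:hessian}
\del_\zeta\del_{\bar\zeta}A_g(u_\zeta)\big|_{\zeta=0}=\operatorname{Im}\oint\IP{\N^+_\vartheta W,W}_g.
\end{equation}
Both sides are continuous in $w,v\in\mathcal W^n$, so we may assume that $w$ and $v$ are holomorphic near $\overline\D$. Let $\mu$ be the pullback of $g$ under $(z,\zeta)\mapsto u_\zeta(z)$. The pluriclosed condition reads
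\[
\del_\zeta\del_{\bar\zeta}\mu_{z\bar z}=2\operatorname{Re}\,\del_{\bar z}\left(\del_\zeta\mu_{z\bar\zeta}-\tfrac12\del_z\mu_{\zeta\bar\zeta}\right).
\]
At $\zeta=0$ we have $\mu_{\zeta\bar\zeta}=|W|^2$, and by \eqref{f:bismut},
\[
\del_\zeta\mu_{z\bar\zeta}=\left(g_{j\bar m}\del_zW^j+W^k\del_kg_{j\bar m}\,\del_zu^j\right)\overline{W^m}=\IP{\N^+_zW,W}.
\]
Stokes' formula $\frac1\pi\int_\D\del_{\bar z}F=\oint zF$ now shows that the left side of \eqref{f:hessian} equals
\[
\operatorname{Re}\oint z\left(\IP{\N^+_zW,W}-\IP{W,\N^+_{\bar z}W}\right)=\operatorname{Re}\oint\IP{(z\N^+_z-\bar z\N^+_{\bar z})W,W}.
\]
Since $\del_\vartheta=\ii(z\del_z-\bar z\del_{\bar z})$, this proves \eqref{f:hessian}.

Set $q_j=\operatorname{Im}\oint\IP{\N^+_\vartheta E_j,E_j}$. For $W=z^kE_j$ the right side of \eqref{f:hessian} is $q_j+k$, and $v$ vanishes to order $k$ at the origin.

Finally, let $\Gamma$ be the trace of the connection form of $u^*\N^+$ in the frame $E_j$. For data smooth on $\overline\D$ we have $u^*\rho=\ii\,d\Gamma$, so that $\int_{\del\D}\Gamma=-\ii\int_\D u^*\rho$. This identity holds for any frame, and it extends by dilation to $w$ and $e$ with entries in $\mathcal W$. As our frame is unitary on $\del\D$,
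\[
\sum_jq_j=\frac1{2\pi}\operatorname{Im}\int_{\del\D}\Gamma=-\frac1{2\pi}\int_\D u^*\rho.
\]
The same argument applies after multiplying $e$ on the right by a constant unitary matrix. This completes the proof of Proposition \ref{p:frame}. \qed

\end{document}
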